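# The exact set of extinction rates for fast diffusion on bounded domains

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Fix $n\ge2$ and $1<p<\frac{n+2}{n-2}$ (any $p>1$ if $n=2$), and put $m=1/p$. A *domain* is a smooth, bounded, connected open set $\Omega\subset\mathbb R^n$. A bounded nonnegative solution $w\not\equiv0$ of $w_\tau=\Delta w^m$, $w|_{\partial\Omega}=0$, vanishes at a finite time $\tau_*$. The substitution
$$w=((1-m)(\tau_*-\tau))^{\frac1{1-m}}v^p,\qquad t=\tfrac m{1-m}\log\tfrac{\tau_*}{\tau_*-\tau}$$
gives
$$\partial_t(v^p/p)=\Delta v+v^p,\qquad v|_{\partial\Omega}=0.\tag{1}$$
As $t\to\infty$, $v$ converges to a *profile* $V$, that is, a positive solution of $-\Delta V=V^p$, $V|_{\partial\Omega}=0$ [BH, FS]. The relative error $h=v/V-1$ tends to zero uniformly [BGV].

Let $\mathcal H=L^2(\Omega,V^{p+1}dx)$, with norm $\|\cdot\|$. We write $\|\cdot\|_s$ for unweighted $L^s$ norms. The operator $Bh=-V^{-p}\Delta(Vh)$, with $Vh\in H^1_0(\Omega)$, is positive and self-adjoint on $\mathcal H$. It has compact resolvent, and $B1=1$. Put $L=B-p$ and $N=\ker L$, and let $\Pi$ be the orthogonal projection onto $N$. Equation (1) reads
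$$\partial_t\beta(h)=-\mathcal G(h),\qquad \beta(h)=\frac{(1+h)^p-1}{p},\qquad \mathcal G(h)=Bh-p\beta(h).\tag{2}$$
Here $\mathcal G$ is the $\mathcal H$-gradient of $\mathcal E(h)=E(V(1+h))-E(V)$, where $E(v)=\frac12\int|\nabla v|^2-\frac1{p+1}\int v^{p+1}$.

### Previous results

If $N=0$, convergence is exponential (Bonforte–Figalli [BF]; see also Akagi [A]). In general $h=O(t^{-\gamma})$ for an unspecified $\gamma>0$ (Jin–Xiong [JX]).

Choi, McCann and Seis [CMS] proved a dichotomy: either $h$ decays exponentially, at least at the rate of the spectral gap, or $\|h(t)\|\ge c/t$. They expanded $h$ in eigenmodes in the first case. They excluded the second case when the nearby profiles form a manifold tangent to $N$.

Choi and Seis [CS] constructed invariant manifolds for a truncated equation, and noted that neither the rate nor the shape of slow convergence was known. Akagi, Ikoma and Maekawa [AIM] recently obtained exponential rates for Morse–Bott profiles and proved their optimality on thin annuli. To my knowledge, no slowly converging solution of (1) was known to exist.

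More is known for analytic parabolic equations on closed manifolds. Choi and Hung [CH], building on [KMP], showed that slow solutions have a limiting direction and decay like $t^{-1/(\ell-2)}$ with $\ell\ge3$ rational; see [Li] for Ricci flow. There the Adams–Simon positivity condition yields slow solutions [AS, CCR], and a weaker nonnegativity condition is necessary [CH]. These results do not cover (2), which is singular at $\partial\Omega$.

### New results

Set
$$\Gamma_*=\{1\}\cup\big(\mathbb Q\cap(0,\tfrac12]\big).$$

**Theorem A (exact asymptotics).** For each profile $V$ there is a finite set $\Gamma(V)\subset\Gamma_*$ such that every solution converging to $V$ satisfies exactly one of the following.

1. $h(t)=0$ for all large $t$.
2. $e^{\lambda t}h(t)\to\varphi$ in $L^\infty(\Omega)$, where $\lambda>0$ and $0\ne\varphi\in\ker(L-\lambda)$.
3. $t^\gamma h(t)\to\varphi$ in $L^\infty(\Omega)$, where $\gamma\in\Gamma(V)$ and $0\ne\varphi\in N$.

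In case 3 we call the solution *slow, with rate* $\gamma$. In the original variables, the relative error is then of exact order $|\log(\tau_*-\tau)|^{-\gamma}$.

**Theorem B (all these rates occur).** For every $n\ge2$, every subcritical $p$ and every $\gamma\in\Gamma_*$, some domain in $\mathbb R^n$ carries a slow solution with rate $\gamma$. Thus, for each fixed $n$ and $p$, the set of algebraic rates over all domains is exactly $\Gamma_*$.

In particular, the bound $c/t$ of [CMS] is attained, no rate in $(\frac12,1)$ occurs, and the exponent in [JX] cannot be chosen independently of the domain.

Let $K=\dim N$. A *reduction* at $V$ is an analytic map $S$ from a neighbourhood of $0\in\mathbb R^K$ to $L^\infty\cap D(B)$ such that $S(0)=0$, $DS(0)$ is an isomorphism onto $N$, and
$$\|\mathcal G(S(x))\|\le C|\nabla f(x)|,\qquad f:=\mathcal E\circ S.\tag{3}$$
We call $f$ a *reduced energy*. The Lyapunov–Schmidt construction provides one (§3).

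**Theorem C (criterion for slow convergence).** Let $f$ be any reduced energy at $V$. A slow solution converging to $V$ exists if and only if $0$ is not a local maximum of $f$. Non-strict maxima count as maxima.

**Theorem D (every jet occurs).** Let $K\ge1$ and $k\ge3$, and let $P_0=O(|x|^3)$ be a polynomial on $\mathbb R^K$ of degree at most $k$. For every $n\ge2$ and every subcritical $p$, some domain in $\mathbb R^n$ has a profile with $\dim N=K$ and a reduced energy
$$f(x)=\kappa P_0(x)+O(|x|^{k+1}),\qquad\kappa>0.$$

For example, $P_0=-x_1^4+x_2^6$ gives slow solutions and $P_0=-x_1^4-x_2^6$ does not. So no condition on the leading term of $f$, such as those of Adams–Simon type, decides the question. The domains we construct have many small holes; nothing is claimed about convex domains.

We use one estimate from [CMS, Proposition 4.4]: if $h$ solves (2) and $\|h(t)\|_\infty\to0$, then
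$$\|h(t)\|_\infty+\|\partial_th(t)\|_\infty\le C\|h(t-1)\|\quad\text{for large }t.\tag{4}$$
Auxiliary notation is local to each section.

## 2. A sup bound independent of the domain

**Lemma 1.** Let $D\subset\mathbb R^n$ be open, let $q\ge0$ be bounded, and put $\mathfrak a(\phi,\psi)=\int(\nabla\phi\cdot\nabla\psi+q\phi\psi)$. Assume $\|\phi\|_{p+1}^2\le C_S\,\mathfrak a(\phi,\phi)$ on $H^1_0(D)$. Let $V\in H^1_0(D)$ be positive, with $(-\Delta+q)V\ge0$. Put $d\mu=V^{p+1}dx$ and $Bg=V^{-p}(-\Delta+q)(Vg)$.

Suppose $g\in H^1(-1,0;L^2(\mu))$, $Vg\in L^2(-1,0;H^1_0(D))$, and
$$|\sigma(g)\partial_tg+Bg|\le C_0(|g|+A),$$
where $\sigma:\mathbb R\to[\frac12,2]$ is continuous and $A\ge0$ is constant. Then
$$\|g(0)\|_\infty\le C(p,C_S,C_0)\big(\|g\|_{L^2(-1,0;L^2(\mu))}+A\big).$$

*Proof.* We use De Giorgi's iteration. For $M>A$ set
$$k_j=M(2-2^{-j}),\quad t_j=-\tfrac12(1+2^{-j}),\quad g_j=(g-k_j)_+,\quad Y_j=M^{-2}\int_{t_j}^0\!\int g_j^2\,d\mu\,dt.$$
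Since $V$ is a supersolution,
$$\mathfrak a(Vg,Vg_j)\ge\mathfrak a(Vg_j,Vg_j)\ge C_S^{-1}\|g_j\|^2_{L^{p+1}(\mu)}.$$
Also, $\sigma(g)g_j\partial_tg$ is the time derivative of $\int_{k_j}^g\sigma(s)(s-k_j)_+ds\asymp g_j^2$. Where $g_{j+1}>0$, we have $|g|+A\le2^{j+4}g_j$. Testing with $g_{j+1}$ times a cutoff in time gives
$$\sup_{t\ge t_{j+1}}\|g_{j+1}\|^2_{L^2(\mu)}+\int_{t_{j+1}}^0\|g_{j+1}\|^2_{L^{p+1}(\mu)}dt\le C2^jM^2Y_j.$$
By interpolation, the left side controls the squared space-time $L^s$ norm of $g_{j+1}$, where $s=\frac{4p}{p+1}>2$. The set $\{g_{j+1}>0,\ t>t_j\}$ has measure at most $4^{j+1}Y_j$. Hölder's inequality gives $Y_{j+1}\le C8^jY_j^{2-2/s}$.

If $M$ is a large multiple of $\|g\|_{L^2L^2}+A$, then $Y_j\to0$, so $g(0)\le2M$. The same applies to $-g$. ∎

The lemma applies to time-independent $g$. In particular, eigenfunctions of $L$ are bounded.

## 3. Reduction to finite dimensions

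**Existence of a reduction.** By the maximum principle, $B^{-1}$ is bounded on $L^\infty$. So the map
$$(h,c)\mapsto(h-pB^{-1}\beta(h)-c,\ \Pi h)$$
is analytic near $0$ in $L^\infty\times N$. Its derivative at $0$ is invertible on $\mathcal H\times N$ by the spectral theorem. It is also invertible on $L^\infty\times N$: if $h-pB^{-1}h$ is bounded, then Lemma 1 bounds $B^{-1}h$.

Let $(S(x),c(x))$ be the local preimage of $(0,x)$, for $x\in N$. Then $S=pB^{-1}\beta(S)+c$ is analytic into $D(B)$, $DS(0)=\mathrm{id}_N$, and $\mathcal G(S)=pc=\nabla f$. Thus $S$ is a reduction.

Now let $S$ be any reduction. Using $\Pi\beta(S)$ as a new analytic coordinate, we may assume that
$$x\in N,\qquad \Pi\beta(S(x))=x,\qquad DS(0)=\mathrm{id}_N.$$
We have $\mathcal G(S(x))=O(|x|^2)$ and $\nabla f=DS^*\mathcal G(S)$. Hence $f=O(|x|^3)$ and, by (3),
$$\nabla f=\Pi\mathcal G(S)+O(|x||\nabla f|).\tag{5}$$

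**Proposition 2.** There are a continuous flow $\phi_t$ on $N$, with $C^1$ trajectories and $\phi_t(0)=0$, a map $\Psi:N\to L^\infty$, and $\eta>0$ with the following properties.

(a) Near $0$, $\|\Psi(x)\|_\infty\le C|x|$ and $\|\Psi(x)-x\|\le C|x|^2$. While a trajectory $x(t)$ stays near $0$, $\Psi(x(t))$ solves (2).

(b) Near $0$, trajectories satisfy
$$|\dot x+\nabla f(x)|\le C|x||\nabla f(x)|.\tag{6}$$

(c) For every solution of (2) with $\|h(t)\|_\infty\to0$, there is a trajectory $x(t)\to0$ with $\int_{t-1}^t\|h(s)-\Psi(x(s))\|^2ds=O(e^{-2\eta t})$.

*Proof.* We use the Lyapunov–Perron method in weighted $L^2$ spaces, as in [Mi].

*Construction.* Replace $\beta(s)$ by $s+\zeta(s/\epsilon)(\beta(s)-s)$, where $\zeta\in C_c^\infty$ equals $1$ on $[-1,1]$. The function $\mathcal N(s)=s-\beta^{-1}(s)$ is then bounded, and $|\mathcal N'(s)|\le C\min(\epsilon,|s|)$. For $u=\beta(h)$, the modified equation is
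$$\partial_tu+Lu=B\mathcal N(u).\tag{7}$$
At first we interpret (7) mode by mode.

Take $\eta>0$ smaller than $|\lambda|$ for every nonzero eigenvalue $\lambda$ of $L$. Put
$$X=L^2(\mathbb R,e^{-2\eta|t|}dt;\mathcal H),\qquad X_+=L^2(\mathbb R,e^{2\eta t}dt;\mathcal H)\subset X.$$
For $F\in X$, the problem $\partial_tu+Lu=BF$, $\Pi u(0)=x$, has a unique solution $u=x+\mathcal IF$ in $X$, and $\mathcal I$ is bounded. Indeed, on a mode $\lambda\ne0$, $\mathcal I$ is convolution with $\pm(\lambda+p)e^{-\lambda t}$ restricted to the half-line where this decays. Its norm is at most $(\lambda+p)/(|\lambda|-\eta)$, which is bounded uniformly in $\lambda$. On $N$ it is $p\int_0^tF$. Using $-p\int_t^\infty F$ on $N$ instead gives a bounded solution operator $\mathcal I_+$ on $X_+$.

Fix $\epsilon$ small. By contraction, (7) has a unique solution $u_x\in X$ with $\Pi u_x(0)=x$. Moreover $u_0=0$ and $\|u_x-u_{x'}\|_X\le C|x-x'|$. Define
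$$\phi_t(x)=\Pi u_x(t)=x+p\int_0^t\Pi\mathcal N(u_x)\,ds.$$
Uniqueness gives $u_x(\cdot+s)=u_{\phi_s(x)}$, so $\phi$ is a continuous flow. Since $\mathcal N$ is bounded, $\|u_x(\cdot+s)-u_x\|_X\le C|s|$.

Thus $u_x$ and $h_x=\beta^{-1}(u_x)$ lie in $H^1_{\rm loc}(\mathbb R;\mathcal H)$, and the equation gives $h_x\in L^2_{\rm loc}(\mathbb R;D(B))$. By (7), $B^{-1}u_x$ is $C^1$ in time, and so are the trajectories.

Set $\Psi(x)=h_x(0)$. Lemma 1 gives $\|\Psi(x)\|_\infty\le C|x|$. So the modification of $\beta$ is inactive while $x(t)$ is small.

*Proof of (b) and the rest of (a).* By (7), the norm of $B^{-1}(u_x-u_{x'})$ in $H^1(0,1;\mathcal H)$ is at most $C|x-x'|$. Evaluate at time $0$, take $x'=\phi_s(x)$ and let $s\to0$. This gives $\|B^{-1}\partial_tu\|\le C|\dot x|$ for $u=u_x$.

Let $\tilde u=\beta(S(x))$. At time $0$ we have $\Pi(u-\tilde u)=0$ and
$$-B^{-1}\big(\partial_tu+\mathcal G(S)\big)=B^{-1}L(u-\tilde u)-\big(\mathcal N(u)-\mathcal N(\tilde u)\big).$$
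The last bracket has norm at most $C|x|\|u-\tilde u\|$, and $B^{-1}L$ has a bounded inverse on $N^\perp$. With (3), this gives $\|u-\tilde u\|\le C(|\dot x|+|\nabla f|)$.

Applying $\Pi$ to the identity and using (5), we get $|\dot x+\nabla f|\le C|x|(|\dot x|+|\nabla f|)$, which implies (6). It follows that $\|u-\tilde u\|\le C|x|^2$, which completes (a).

*Proof of (c).* After a time shift, $u=\beta(h)$ solves (7) for $t\ge0$. Let $\theta$ be smooth, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. The map
$$z\mapsto\mathcal I_+\big(\mathcal N(\theta u+z)-\theta\mathcal N(u)-\theta'B^{-1}u\big)$$
sends $X_+$ to itself, because for $z=0$ the argument has compact support in time. It is a contraction. For its fixed point, $\theta u+z\in X$ solves (7), so it equals some $u_x$. This gives the estimate. Finally, $x(t)$ is Lipschitz and $\int_{t-1}^t|x|^2\to0$, so $x(t)\to0$. ∎

## 4. The finite-dimensional flow

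We work in a small closed ball on which (6) holds, together with the Łojasiewicz inequality $|\nabla f|\ge c|f|^\vartheta$, $0<\vartheta<1$ [Ł]. There
$$\tfrac d{dt}f\le-\tfrac12|\nabla f|^2,\qquad|\dot x|\le2|\nabla f|.$$
Three consequences follow.

* **(L1)** A piece of trajectory in $\{f>0\}$ starting at $x$ has length at most $Cf(x)^{1-\vartheta}$.
* **(L2)** If a trajectory stays in the ball with $f\ge0$ for all $t\ge0$, then $f\to0$ along it.
* **(L3)** Along a nonzero trajectory that stays in the ball and tends to $0$, we have $f>0$. Otherwise $f$, $\nabla f$ and $\dot x$ would all vanish from some time on.

*Definable* means globally subanalytic. We use the following standard facts [DM]: closure under first-order definitions, definable choice, curve selection, and the finiteness of countable definable sets. Definable functions of one variable have convergent Puiseux expansions. In a definable family, they have a uniformly bounded number of monotone $C^1$ pieces.

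Write $x=r\theta$ with $|\theta|=1$, and let $\nabla_\theta$ be the gradient on the unit sphere. On $\{f>0\}$ put
$$a=\frac{r\partial_rf}{f},\qquad b=\frac{|\nabla_\theta f|}{f},\qquad G_\kappa=\log\frac f{r^\kappa}.$$
Lemma 3 and Proposition 4 follow the method of [KMP] and [CH]. We include proofs because we need the intermediate statements and the exclusion of exponents in $(3,4)$.

**Lemma 3.** There is a finite set $\Lambda\subset\mathbb Q\cap(\{3\}\cup[4,\infty))$ with the following properties. Let $\ell_1\le\ell_2$ be rational, and let $Z=\{x\ne0:r^{\ell_2}\le f\le r^{\ell_1}\}$.

(a) If $[\ell_1,\ell_2]\cap\Lambda=\emptyset$, then $b\to\infty$ as $x\to0$ in $Z$.

(b) If $[\ell_1,\ell_2]\cap\Lambda=\{\ell\}$, then $|a-\ell|\le r^\delta(1+b)$ on $Z$ near $0$, for some $\delta\in(0,1)$. For each $M$, the function $G_\ell$ is bounded on $Z\cap\{b\le M\}$ near $0$.

*Proof.* An *arc* is a definable curve $r\mapsto r\theta(r)$ in $\{f>0\}$, defined for small $r>0$. Along an arc, $r|\theta'|\to0$, and $f\sim cr^\ell$ for a rational $\ell$, its *order*. Differentiating $\log f$ along the arc gives
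$$|a-\ell|=o(1+b).\tag{8}$$
Let $\Lambda$ be the set of orders of arcs on which $b$ is bounded. By (8) and curve selection, $\Lambda$ is the set of finite limits of $a(x_j)$ along sequences $x_j\to0$ with $b(x_j)$ bounded. So $\Lambda$ is definable and countable, hence finite.

Let $\ell\in\Lambda$, and let $d\ge3$ be the order of vanishing of $f$. The function $\Phi=r^{-d}f$ is smooth in $(r,\theta)$ up to $r=0$. Along an arc of order $\ell$ with $b$ bounded,
$$r\partial_r\Phi/\Phi=a-d\to\ell-d.$$
If $\ell\ne d$, this forces $\Phi=O(r)$, so $\ell\ge d+1$. Hence $\ell=3$ or $\ell\ge4$.

Arcs in $Z$ have order in $[\ell_1,\ell_2]$. Curve selection therefore gives (a) and the last claim in (b). In case (b), (8) shows that $|a-\ell|/(1+b)\to0$ along every arc in $Z$, whether $b$ is bounded or tends to infinity. So the supremum of this ratio over $Z\cap\{|x|=r\}$ tends to $0$. Being definable, it is at most $r^\delta$ for small $r$. ∎

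Along a trajectory in $\{f>0\}$, use the time $s$ given by $ds=fr^{-2}dt$, and denote $d/ds$ by a prime. By (6),
$$(\log r)'=-a+O(r(|a|+b)),\qquad\theta'=-\nabla_\theta f/f+O(r(|a|+b)).$$
Therefore
$$G_\kappa'=-a(a-\kappa)-b^2+O(r(1+a^2+b^2)).\tag{9}$$
In particular, $G_\kappa'<0$ when $r$ is small and $b$ is large. By Lemma 3(a),
$$\text{for rational }\kappa\notin\Lambda,\qquad G_\kappa'<0\ \text{ on }\{f=r^\kappa\}\text{ near }0.\tag{10}$$

**Proposition 4.** For a nonzero trajectory tending to $0$, the limit $\ell=\lim\log f/\log r$ exists and lies in $\Lambda$. Moreover, $t^{1/(\ell-2)}x(t)$ has a nonzero limit.

*Proof. The exponent.* By (L3) and (10), each $G_\kappa$ with $\kappa\in\mathbb Q\setminus\Lambda$ eventually has constant sign. So $\ell$ exists in $[3,\infty]$. It is finite, since $r\le Cf^{1-\vartheta}$ by (L1).

Because $G_{\ell+1}\to+\infty$, (9) shows that $b$ is bounded along a sequence of times $t_j\to\infty$. By Lemma 3, $\ell\in\Lambda$, and $G=G_\ell$ is bounded along this sequence.

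*The rate.* By Lemma 3(b), eventually
$$(\log r)'=-\ell+O(r^\delta(1+b)),\qquad G'\le-b^2+Cr^\delta(1+b^2).$$
Hence, for any fixed $0<\alpha<\delta$, eventually
$$(G+r^\alpha)'\le-c(b+r^{\alpha/2})^2.\tag{11}$$
So $G$ has a finite limit $G_\infty$, and $\int(b^2+r^\alpha)\,ds<\infty$. It follows that $\log r+\ell s$ converges. Integrating $dt/ds=r^{2-\ell}e^{-G}$ gives
$$t\sim\frac{e^{-G_\infty}}{\ell(\ell-2)}\,r^{2-\ell}.$$

*The direction.* Put $F=f/r^\ell$ and $F_\infty=e^{G_\infty}$. For $0<u<1$ define
$$\psi(r,u)=\min\big(\{1\}\cup\{|\nabla_\theta F(r\theta)|:\ |F(r\theta)-F_\infty|=u\}\big).$$
Where $\psi<1$, choose a minimizer $\theta(r,u)$ definably. Differentiating the constraint gives $1\le\psi\,|\partial_u\theta|$ for all but finitely many such $u$. The curves $\theta(r,\cdot)$ have uniformly bounded length, so $\int_0^1du/\psi(r,u)\le C$.

By Fatou's lemma, the definable function $\psi_0(u)=\lim_{r\to0}\psi(r,u)$ has an integrable reciprocal. Hence $\psi_0(u)\ge2u^{\vartheta_1}$ for small $u$, with some rational $\vartheta_1\in[\frac12,1)$. For each small $u$, we then have $\psi(r,u)\ge u^{\vartheta_1}$ when $r$ is below a positive threshold. This threshold is definable in $u$, so it is at least $u^J$ for some $J$. Along the trajectory we conclude that
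$$|G-G_\infty|^{\vartheta_1}\le C(b+r^{\vartheta_1/J}).$$

Take $\alpha<\min(\delta,1/J)$ and $H=G-G_\infty+r^\alpha$. By (11), $H$ decreases strictly to $0$, and we have just shown that $H^{\vartheta_1}\le C(b+r^{\alpha/2})$. Thus
$$-(H^{1-\vartheta_1})'\ge c(b+r^{\alpha/2})\ge c|\theta'|.$$
So $\theta$ has finite length and converges. ∎

The next result produces the exponents larger than $4$.

**Proposition 5.** For each rational $\ell>4$ there is a quartic polynomial $P_0=O(|X|^3)$ with the following property. Suppose $f=\kappa P_0(X)+O(|X|^{k+1})$ in some analytic local coordinates $X$ centred at $0$, with $\kappa>0$ and $k\ge\ell$. Then some trajectory tends to $0$ with exponent $\ell$.

*Proof.* Write $\ell=2+j/i$ with positive integers $j>2i$. Put $A=j-i$ and $A'=j-2i$. In the $2A$ variables $X=(X_0,Y_1,\dots,Y_A,Z_1,\dots,Z_{A-1})$, let
$$P_0=X_0^3Y_{A'}-X_0^2Y_A+\sum_{l=1}^{A-1}Z_l(X_0Y_{l+1}-Y_1Y_l).$$

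*Coordinates on a cone.* For $X_0>0$ put $u_l=Y_l/X_0$, $\sigma=u_1$ and $z_l=u_{l+1}-\sigma u_l$. Then $u_l=\sigma^l+\sum_{l'<l}\sigma^{l-1-l'}z_{l'}$, so
$$P_0=X_0^3\big(X_0\sigma^{A'}-\sigma^A+\lambda\cdot z\big),$$
where $\lambda_l$ equals $Z_l/X_0$ plus a polynomial in $(X_0,\sigma)$. With $z_\pm=(\lambda\pm z)/2$ this becomes
$$P_0=X_0^3\big(X_0\sigma^{A'}-\sigma^A+|z_+|^2-|z_-|^2\big).\tag{12}$$
Put $\omega=(\sigma,z_+,z_-)$. The map $(X_0,Y/X_0,Z/X_0)\mapsto(X_0,\omega)$ is polynomial with polynomial inverse. So on $\mathcal C=\{X_0>0,\ |\omega|<2\}$, near $0$, we have $r\asymp X_0$, $|\nabla\omega|\le C/r$ and $|\partial_\omega x|\le Cr$.

The only critical point of $-\sigma^A+|z_+|^2-|z_-|^2$ is $\omega=0$. Hence there is $c_1>0$ with the following property: if $x_1\in\mathcal C$ is small and $|\omega(x_1)|=1$, then
$$\text{the ball }|x-x_1|\le c_1|x_1|\text{ lies in }\mathcal C,\text{ and }|\nabla f|\ge c_1|x_1|^2\text{ on it}.\tag{13}$$

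*A linking pair.* Choose rationals $4<\ell_1<\ell<\ell_2<\ell+1$ with $[\ell_1,\ell_2]\cap\Lambda\subset\{\ell\}$. For small $\epsilon>0$ put
$$\mathcal D=\{X_0=\epsilon,\ z_+=0,\ 0\le\sigma\le\epsilon^{1/i},\ |z_-|\le\tfrac12\},\qquad\Sigma=\mathcal C\cap\{\sigma=\tfrac12X_0^{1/i},\ z_-=0\}.$$
Note that $A-A'=i$ and $3+A/i=\ell$. By (12), $P_0\le\epsilon^\ell$ on $\mathcal D$, $P_0\le0$ on $\partial\mathcal D$, and $P_0\ge cX_0^\ell$ on $\Sigma$. Therefore
$$f<r^{\ell_1}\text{ on }\mathcal D,\qquad f<r^{\ell_2}\text{ on }\partial\mathcal D,\qquad f>r^{\ell_2}\text{ on }\Sigma\text{ near }0.$$

For $x\in\mathcal D$, let $\tau(x)\in[0,\infty]$ be the first time at which $f\le r^{\ell_2}$ along $\phi_t(x)$. Up to this time the trajectory has three properties.

* By (L1), it stays in a ball about $0$ whose radius tends to $0$ with $\epsilon$.
* By (10), it satisfies $f<r^{\ell_1}$.
* It stays in $\mathcal C$. To leave, it would have to reach a point $x_1$ with $|\omega|=1$ and then exit the ball in (13). That would decrease $f$ by at least $c|x_1|^3>|x_1|^{\ell_1}>f(x_1)$, which is impossible.

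By (10), $\tau:\mathcal D\to[0,\infty]$ is continuous. Given $t_0>0$, evaluate $(\sigma-\frac12X_0^{1/i},z_-)$ at $\phi_{\min(t_0,\tau(x))}(x)$. This defines a continuous map $\mathcal D\to\mathbb R^A$. On $\partial\mathcal D$, where $\tau=0$, it is the translation taking the centre of $\mathcal D$ to $0$. By degree theory it has a zero. At that zero the stopped trajectory lies on $\Sigma$, so $\tau>t_0$.

By compactness, $\tau(x)=\infty$ for some $x\in\mathcal D$. Along its trajectory $r^{\ell_2}<f<r^{\ell_1}$, and $f\to0$ by (L2). So the trajectory tends to $0$, and its exponent is $\ell$ by Proposition 4. ∎

## 5. Proofs of Theorems A, B and C

**Proof of Theorem A.** Put $\Gamma(V)=\{1/(\ell-2):\ell\in\Lambda\}\subset\Gamma_*$. By (2) and (4), for large $t$,
$$\|\partial_th+Lh\|_\infty=\|p(\beta(h)-h)+(1-\beta'(h))\partial_th\|_\infty\le C\|h(t-1)\|^2.\tag{14}$$
Let $x(t)$ be the trajectory from Proposition 2(c).

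*Suppose $x\not\equiv0$.* By Proposition 4, $t^\gamma x(t)\to\varphi\in N\setminus\{0\}$ for some $\gamma\in\Gamma(V)$. By Proposition 2,
$$\int_{t-1}^t\|h(s)-t^{-\gamma}\varphi\|^2ds=o(t^{-2\gamma}).$$
Lemma 1 gives $\|h(t)\|_\infty=O(t^{-\gamma})$, so the right side of (14) is $O(t^{-2\gamma})$. Applying Lemma 1 to $s\mapsto h(s)-t^{-\gamma}\varphi$ on $[t-1,t]$ gives case 3.

*Suppose $x\equiv0$.* Lemma 1 and (4) give $\|h\|_\infty+\|\partial_th\|_\infty=O(e^{-\eta t})$. Assume that case 1 fails. We exclude superexponential decay by the classical Dirichlet quotient argument. Where $h\ne0$, put
$$\sigma=\beta'(h),\quad H=\langle\sigma h,h\rangle,\quad\mathcal R=\langle Bh,h\rangle/H,\quad z=Bh-\mathcal R\sigma h.$$
Then $z\perp h$, and $\partial_th=-z/\sigma+(p-\mathcal R)h+O(h^2)$ pointwise. Hence
$$\dot H=\big(2p-2\mathcal R+O(e^{-\eta t})\big)H,$$
$$H\dot{\mathcal R}=2\langle z,\partial_th\rangle-\mathcal R\langle h\,\partial_t\sigma,h\rangle\le Ce^{-\eta t}(1+\mathcal R)H.$$
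Starting from a large time at which $h\ne0$, we find that $\mathcal R$ stays bounded and $H\ge ce^{-Ct}$.

So $\lambda=\sup\{\lambda':\|h(t)\|=O(e^{-\lambda't})\}$ lies in $(0,\infty)$, and the right side of (14) is $O(e^{-3\lambda t/2})$. Choose $\lambda'\in(\lambda,3\lambda/2)$ so that $(\lambda,\lambda']$ contains no eigenvalue of $L$.

By Duhamel's formula, the part of $h$ with spectrum above $\lambda'$ is $O(e^{-\lambda't})$. Each mode with eigenvalue $\lambda_j\le\lambda$ equals $c_je^{-\lambda_jt}+O(e^{-\lambda't})$, and $c_j=0$ if $\lambda_j<\lambda$. Thus $\|h-e^{-\lambda t}\varphi\|=O(e^{-\lambda't})$ for some $\varphi\in\ker(L-\lambda)$. By the definition of $\lambda$, we have $\varphi\ne0$. Lemma 1 gives the same bound in $L^\infty$, which is case 2. ∎

Conversely, by Proposition 2(a), a trajectory tending to $0$ with exponent $\ell$ gives a slow solution with rate $1/(\ell-2)$.

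**Proof of Theorem C.** A slow solution gives a nonzero trajectory tending to $0$. By (L3), $0$ is then not a local maximum of $f$.

For the converse we use a standard limiting argument (compare [HM]). Take $x_j\to0$ with $f(x_j)>0$. Along the backward trajectory from $x_j$, $f$ increases at a rate bounded below. So this trajectory first reaches the boundary of our small ball at some point $y_j$, after a finite time $t_j$. Since $|\dot x|\le C|x|$, we have $t_j\to\infty$. By (L1),
$$|\phi_t(y_j)|\le|x_j|+Cf(\phi_t(y_j))^{1-\vartheta}\qquad(0\le t\le t_j).$$
Let $y\ne0$ be a limit point of $(y_j)$. Its forward trajectory stays in the ball and satisfies $f\ge0$ and $r\le Cf^{1-\vartheta}$. By (L2) it tends to $0$, so it gives a slow solution. ∎

**Proof of Theorem B, given Theorem D.** If $\gamma=1/j$ with $j\in\{1,2\}$, take $K=1$ and $P_0=x^{j+2}$. Theorem C gives a slow solution, and its exponent must be $j+2$. If $\gamma<\frac12$, take $P_0$ from Proposition 5 with $\ell=2+1/\gamma$, and apply Theorem D with $k\ge\ell$. ∎

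## 6. Proof of Theorem D

We place a rectangular array of ground states of $-\Delta u+u=u^p$ far apart. To leading order, each row and each column can slide freely along itself. Small potentials couple these sliding modes to produce any prescribed jet. We then replace the potential by small holes.

The tools are multi-bump reduction [AM], homogenization by perforation [CM], and a fixed-point stability argument in the spirit of [CdV]. Jet realization with a variable nonlinearity appears in [DP]; here only the domain varies.

Let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^p$ in $H^1(\mathbb R^n)$. We use these classical facts [GNN, Kw, AM]:

* $Q$ is real analytic and radially decreasing.
* $Q(r)\sim cr^{-(n-1)/2}e^{-r}$ and $Q'/Q\to-1$. By the ODE, it follows that $|\partial^\alpha Q|\le C_\alpha Q$.
* The kernel of $-\Delta+1-pQ^{p-1}$ in $H^1$ is spanned by $\partial_1Q,\dots,\partial_nQ$.

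### 6.1. Good families

Let $\mathcal P$ be the space of polynomials on $\mathbb R^K$ of degree at most $k$ that vanish at $0$, with a Euclidean norm. Let $\mathbb B\subset\mathcal P$ be the closed unit ball about $P_0$. Let $\mathcal U$ be a closed ball about $0$ in a Euclidean space with linear coordinates $(x,z)$, where $x\in\mathbb R^K$.

A continuous family $\mathbb B\ni P\mapsto g_P\in C^{k+2}(\mathcal U)$ is *good* if two conditions hold.

1. The function $g_P(0,\cdot)$ has a nondegenerate interior critical point $z_P$ that depends continuously on $P$.
2. Let $z_P(x)$ be its continuation as a critical point of $g_P(x,\cdot)$. Let $J(P)\in\mathcal P$ be the Taylor polynomial of $g_P(x,z_P(x))-g_P(0,z_P)$. Then, for some $\kappa>0$, we have $|\kappa^{-1}J(P)-P|<1$ on $\mathbb B$.

By the implicit function theorem and compactness, every continuous family that is uniformly $C^{k+2}$-close to a good family is good. For a good family, $P\mapsto P_0+P-\kappa^{-1}J(P)$ maps $\mathbb B$ continuously into itself. Brouwer's theorem gives
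$$J(P)=\kappa P_0\quad\text{for some }P\in\mathbb B.\tag{15}$$

### 6.2. A lattice model

Powers of linear forms span the homogeneous polynomials of each degree. So there are linear forms $l_1,\dots,l_M$ on $\mathbb R^K$, with $M>K$ and $l_j(x)=x_j$ for $j\le K$, such that
$$P=\sum_{j=1}^M\pi_{j,P}\circ l_j\qquad(P\in\mathcal P).$$
Here the $\pi_{j,P}$ are polynomials in one variable that depend linearly on $P$. We can arrange that $\pi_{j,P}'(0)=0$ for $j>K$.

Let $\mathcal A=\{(i,j)\in\mathbb Z^2:K<i\le M,\ 1\le j\le M\}$, viewed as a subset of $\mathbb R^n$. For $y=(y_\nu)\in(\mathbb R^n)^{\mathcal A}$ put
$$I(y)=\sum_{|\nu-\nu'|=1}e^{-(\nu-\nu')\cdot(y_\nu-y_{\nu'})},$$
where the sum is over unordered pairs in $\mathcal A$.

**Lemma 6.** There are linear coordinates $y=(x,z)$ with the following property. For each ball $\mathcal U$ there are $W_{\nu,P}\in C_c^\infty(\mathbb R^n)$, affine in $P$, such that the family
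$$G_P(y)=-I(y)+\tfrac12\sum_\nu(W_{\nu,P}*Q^2)(y_\nu)$$
is good.

*Proof.* Write $y_{ij}=(\xi_{ij},\zeta_{ij},y'_{ij})\in\mathbb R\times\mathbb R\times\mathbb R^{n-2}$. Let $z''$ list all differences $\xi_{ij}-\xi_{i+1,j}$ and $\zeta_{ij}-\zeta_{i,j+1}$, and all $y'_{ij}$. The function $I$ is the sum of the exponentials of these differences. So
$$I_0=I-I(0)-DI(0)y+\sum|y'_{ij}|^2$$
depends only on $z''$, and has a nondegenerate minimum, equal to $0$, at $z''=0$.

Put $\xi_j=\xi_{Mj}$, $\zeta_i=\zeta_{i1}$ and $x=(\xi_1,\dots,\xi_K)$. For $i>K$ put
$$\omega_i=\xi_i-l_i(x)=:\sum_jA_{ij}\xi_j.$$
With $z'=(\omega_i,\zeta_i)_{i>K}$ and $z=(z',z'')$, the pair $(x,z)$ is a linear coordinate system. Define
$$\mathcal W_P(y)=\sum_j\pi_{j,P}(\xi_{Mj})+\sum_{i,j}A_{ij}\zeta_{ij}\xi_{ij}.$$
Each term depends on a single $y_\nu$. On $\{z''=0\}$,
$$\mathcal W_P=\sum_{j\le K}\pi_{j,P}(x_j)+\sum_{i>K}\big(\pi_{i,P}(l_i(x)+\omega_i)+\zeta_i\omega_i\big).$$
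As a function of $z'$, this has the nondegenerate critical point $\omega_i=0$, $\zeta_i=-\pi_{i,P}'(l_i(x))$. The critical value is $P(x)$.

Let $G_P^\epsilon=-I_0+\epsilon\mathcal W_P$. As $\epsilon\to0$,
$$\epsilon^{-1}G^\epsilon_P(x,z',\sqrt\epsilon z'')\to-\tfrac12D^2I_0(0)[z'',z'']+\mathcal W_P(x,z',0)$$
in $C^\infty_{\rm loc}$, uniformly in $P$. The limit is good, with $z_P=0$ and $J(P)=P$. So $G^\epsilon_P$ is good for some small $\epsilon$. It has the form $-I+\sum_\nu w_{\nu,P}(y_\nu)$, where the $w_{\nu,P}$ are polynomials, affine in $P$.

It remains to approximate finitely many polynomials, in $C^{k+2}$ on a ball, by functions $W*Q^2$ with $W\in C_c^\infty$. A compactly supported distribution $\Upsilon$ that annihilates all these functions satisfies $\Upsilon*Q^2=0$. Its Fourier transform is entire and vanishes near $0$, so $\Upsilon=0$. The Hahn–Banach theorem gives the approximation. ∎

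### 6.3. A reduction that is uniform in the domain

Let $\mathcal T$ be the set of Dirichlet solution operators $T=(-\Delta+q)^{-1}$ on connected open sets $D\subset\mathbb R^n$, where
$$0\le q\le2,\qquad\mathfrak a(\phi,\phi)\ge\tfrac14\|\phi\|_{H^1}^2\ \text{ on }H^1_0(D).$$
Functions are extended by zero. These operators are symmetric and positivity preserving. They are uniformly bounded from $L^{(p+1)/p}(\mathbb R^n)$ to $H^1(\mathbb R^n)\subset L^{p+1}$. Let $T_0$ correspond to $D=\mathbb R^n$ and $q=1$.

For large $R$ put
$$Q_\nu=Q(\cdot-R\nu),\qquad U_y=\sum_\nu Q_\nu(\cdot-y_\nu),\qquad U=U_0.$$
Let $d(T,T')$ be the norm of the operator $\phi\mapsto(T-T')(U^{p-1}\phi)$ on $L^{p+1}$. Write $T_j\to T$ if $T_j\phi\rightharpoonup T\phi$ in $H^1$ for every $\phi\in L^{(p+1)/p}$.

**Lemma 7.** Fix $R$. If $T_j\to T$ in $\mathcal T$, then $T_j\phi\to T\phi$ in $L^{p+1}$ for each $\phi$, and $d(T_j,T)\to0$.

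*Proof.* The functions $u_j=T_j\phi$ converge in $L^{p+1}_{\rm loc}$ by Rellich's theorem. Let $\zeta$ vanish on the ball of radius $s$ and equal $1$ outside the ball of radius $2s$, with $0\le\zeta\le1$ and $|\nabla\zeta|\le2/s$. Then
$$\mathfrak a_j(\zeta u_j,\zeta u_j)=\int\phi\zeta^2u_j+\int|\nabla\zeta|^2u_j^2\to0\quad(s\to\infty),$$
uniformly in $j$. This proves the first claim.

If $\phi_j$ is bounded in $L^{(p+1)/p}$, symmetry and the first claim give $(T_j-T)\phi_j\rightharpoonup0$ in $H^1$. By Rellich's theorem and the decay of $U$, we get $U^{p-1}(T_j-T)\phi_j\to0$ in $L^{(p+1)/p}$. Duality gives the second claim. ∎

Let $\chi\in C_c^\infty(\mathbb R^n;\mathbb R^n)$ be the identity map times a nonzero, nonnegative radial cutoff. For $e\in\mathbb R^n$ set
$$Y(e)=\tfrac1{p+1}\int\chi\,Q(\cdot-e)^{p+1}.$$
This map is analytic, and $DY(0)=-\int\chi\otimes Q^p\nabla Q$ is a positive multiple of the identity.

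Put $\chi_\nu=\chi(\cdot-R\nu)$ and $m_c=1+\sum_\nu c_\nu\cdot\chi_\nu$. On $\mathcal X=L^{p+1}(\mathbb R^n)\times(\mathbb R^n)^{\mathcal A}$ consider the system
$$\mathcal F_T(u,c):=\Big(u-T(m_cu_+^p),\ \big(\tfrac1{p+1}\textstyle\int\chi_\nu u_+^{p+1}\big)_\nu\Big)=\big(0,(Y(y_\nu))_\nu\big).\tag{16}$$

**Lemma 8.** There are $R_0,\rho,\rho_1,\epsilon_1>0$ such that the following holds for $R\ge R_0$ and $T\in\mathcal T$ with $d(T,T_0)\le\epsilon_1$. All bounds are independent of $R$ and $T$.

(a) The map $\mathcal F_T$ is a bi-Lipschitz $C^1$ diffeomorphism from the $\rho_1$-ball about $(U,0)$ onto its image. For $|y|<2\rho$, this ball contains $(U_y,0)$ and a solution $(u(y),c(y))$ of (16). Moreover $u(y)>0$ in $D$, and each $DY(y_\nu)$ is invertible.

(b) Near each such $y_0$, the map $y\mapsto(u(y)/u(y_0),c(y))$ is analytic, with first component in $L^\infty(D)$.

(c) The function $g_T(y)=\frac12\mathfrak a(u,u)-\frac1{p+1}\int u^{p+1}$ satisfies
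$$\nabla_{y_\nu}g_T=DY(y_\nu)^{\top}c_\nu.\tag{17}$$
It is uniformly bounded in $C^j(\mathcal U)$ for every $j$, where $\mathcal U=\{|y|\le\rho\}$.

(d) For fixed $R$, if $T_j\to T$ among such operators, then $g_{T_j}\to g_T$ in $C^\infty(\mathcal U)$.

*Proof.* (a) Define $\mathcal K_\nu$ on $\mathcal X$ as follows. The first component of $\mathcal K_\nu(\dot u,\dot c)$ is
$$T_0(pQ_\nu^{p-1}\dot u+\dot c_\nu\cdot\chi_\nu Q_\nu^p).$$
Its second component has $\nu$-th entry $\dot c_\nu-\int\chi_\nu Q_\nu^p\dot u$, and all other entries zero. This operator is compact.

If $(\dot u,\dot c)\in\ker(1-\mathcal K_\nu)$, then $\dot c_{\nu'}=0$ for $\nu'\ne\nu$, and
$$(-\Delta+1-pQ_\nu^{p-1})\dot u=\dot c_\nu\cdot\chi_\nu Q_\nu^p,\qquad\int\chi_\nu Q_\nu^p\dot u=0.$$
Testing with $\nabla Q_\nu$ gives $\dot c_\nu=0$. The nondegeneracy of $Q$ and the constraint then give $\dot u=0$. So $1-\mathcal K_\nu$ is invertible. By translation, the norm of its inverse does not depend on $R$.

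For $\nu\ne\nu'$ we have $\|\mathcal K_\nu\mathcal K_{\nu'}\|\to0$ as $R\to\infty$. Indeed, the first component of $\mathcal K_{\nu'}$ maps the unit ball into a fixed compact set translated by $R\nu'$. Therefore
$$D\mathcal F_{T_0}(U,0)=1-\sum_\nu\mathcal K_\nu+o(1)=\prod_\nu(1-\mathcal K_\nu)+o(1)$$
has a uniformly bounded inverse.

The maps $D\mathcal F_T$ are uniformly equicontinuous on bounded sets. At $(U,0)$, both $\mathcal F_T-\mathcal F_{T_0}$ and its derivative are $O(d(T,T_0))$. Also, $\mathcal F_{T_0}(U,0)=(0,(Y(0))_\nu)+o(1)$. The quantitative inverse function theorem now gives the diffeomorphism and the solution. For small $\rho_1$ we have $\frac12\le m_c\le2$ and $u\ne0$. So $u>0$ in $D$ by the strong maximum principle.

(b) Let $(u,c)$ be the solution at $y_0$. In (16), substitute $(u(1+h),c')$ and divide the first component by $u$. That component becomes
$$1+h-u^{-1}T\big(m_{c'}u^p(1+h)^p\big).$$
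Since $T(u^p)\le2u$, the operator $h\mapsto u^{-1}T(u^ph)$ has norm at most $2$ on $L^\infty(D)$. So the new system is analytic on $L^\infty(D)\times(\mathbb R^n)^{\mathcal A}$ near $(0,c)$, with uniform bounds on its derivatives of each order.

We claim that its linearization has a uniformly bounded inverse. Take data $(\psi,e)$ with $\|\psi\|_\infty+|e|\le1$. By (a), the equation $D\mathcal F_T(u,c)(\dot u,\dot c)=(u\psi,e)$ has a unique solution, which is uniformly bounded in $\mathcal X$. Write $\dot u=u(\psi+g)$. Then $ug\in H^1_0(D)$, $\int g^2u^{p+1}\le C$, and
$$u^{-p}(-\Delta+q)(ug)=pm_c(g+\psi)+\sum_\nu\dot c_\nu\cdot\chi_\nu.$$
Lemma 1, with $u$ in place of $V$, gives $\|g\|_\infty\le C$. This proves the claim.

The analytic implicit function theorem and the uniqueness in (a) give (b). Repeated differentiation also gives uniform bounds on all derivatives of $c(y)$.

(c) The derivative of $g_T$ in a direction $\dot y$ is $\int(m_c-1)u^p\dot u$, where $\dot u=Du(y)\dot y$. By the constraints, this equals $\sum_\nu c_\nu\cdot DY(y_\nu)\dot y_\nu$, which is (17). The bounds follow from those on $c(y)$.

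(d) By Lemma 7, $\mathcal F_{T_j}\to\mathcal F_T$ pointwise. By (a), the solutions of (16) converge in $\mathcal X$. Since $g_T=\int(\frac12m_c-\frac1{p+1})u^{p+1}$, we get $g_{T_j}\to g_T$ pointwise. By (c), the convergence is smooth. ∎

### 6.4. Potentials

Take $\mathcal U$ from Lemma 8, and then $W_{\nu,P}$ and $G_P$ from Lemma 6. Let $\Theta=Q^p*Q$, a radial function, and let $\varepsilon_R$ be its value at radius $R$.

Since $p>1$, dominated convergence shows that $\Theta/Q$ has a positive finite limit at infinity. Also $|\partial^\alpha\Theta|\le C_\alpha\Theta$. Thus $\varepsilon_R\asymp R^{-(n-1)/2}e^{-R}$, and for each unit vector $\theta$,
$$\varepsilon_R^{-1}\Theta(R\theta+\xi)\to e^{-\theta\cdot\xi}\quad\text{in }C^\infty_{\rm loc}.\tag{18}$$
Put
$$q_P=1+\varepsilon_R\sum_\nu W_{\nu,P}(\cdot-R\nu),\qquad T_P=(-\Delta+q_P)^{-1}\ \text{ on }\mathbb R^n.$$
For large $R$ we have $\frac12\le q_P\le2$ and $d(T_P,T_0)\le\epsilon_1/2$.

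**Lemma 9.** For large $R$, the family $g_{T_P}$ is good.

*Proof.* Fix $1<\tau<\tau'=\min\{\frac{p+1}2,\sqrt2\}$. For bounded numbers $t_\nu\ge0$,
$$\Big|\big(\textstyle\sum t_\nu\big)^p-\sum t_\nu^p\Big|\le C\sum_{\nu\ne\nu'}(t_\nu t_{\nu'})^{\tau'/2},$$
$$\Big|\big(\textstyle\sum t_\nu\big)^{p+1}-\sum t_\nu^{p+1}-(p+1)\sum_{\nu\ne\nu'}t_\nu^pt_{\nu'}\Big|\le C\sum_{\nu\ne\nu'}(t_\nu t_{\nu'})^{\tau'},$$
with sums over ordered pairs. Indeed, if $t_1\ge t_2$ are the two largest numbers, the left sides are $O(t_1^{p-1}t_2)$ and $O(t_1^{p-1}t_2^2+t_1t_2^p)$.

We apply these with $t_\nu=Q_\nu(\cdot-y_\nu)$, for which $\int(t_\nu t_{\nu'})^s=O(e^{-s'R})$ whenever $0<s'<s$. The first inequality gives
$$\|(-\Delta+q_P)U_y-U_y^p\|_{(p+1)/p}=O(e^{-\tau R/2}).$$
Also, $U_y$ satisfies the constraints in (16) up to $O(e^{-R})$. By Lemma 8(a), $\|u(y)-U_y\|_{p+1}+|c(y)|=O(e^{-\tau R/2})$. The equation gives the same bound for $\|u(y)-U_y\|_{H^1}$.

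By Taylor's formula, the energies of $u(y)$ and $U_y$ therefore differ by $O(e^{-\tau R})$. Expanding the energy of $U_y$ with the second inequality gives
$$g_{T_P}(y)=\text{const}-\sum_{|\nu-\nu'|=1}\Theta\big(R(\nu-\nu')+y_\nu-y_{\nu'}\big)+\frac{\varepsilon_R}2\sum_\nu(W_{\nu,P}*Q^2)(y_\nu)+O(e^{-\tau R}).$$
Here each unordered pair contributes $+\Theta$ through the quadratic term and $-2\Theta$ through the power term. Pairs with $|\nu-\nu'|\ge\sqrt2$ are absorbed in the remainder.

By Lemma 8(c), the remainder is bounded in every $C^j(\mathcal U)$. By interpolation, its $C^{k+2}$ norm is $O(e^{-\tau(1-(k+2)/j)R})$, which is $o(\varepsilon_R)$ for large $j$. By (18),
$$\varepsilon_R^{-1}(g_{T_P}-\text{const})\to G_P\quad\text{in }C^{k+2}(\mathcal U),$$
uniformly in $P$. The family is continuous by Lemma 8(d), so it is good for large $R$. ∎

### 6.5. Replacing the potential by holes

Fix such an $R$. For $\delta>0$ and $a\in\delta\mathbb Z^n$, let $\mathcal B_a$ be the open ball of radius $\delta/3$ about $a$. Let $H_a\subset\mathcal B_a$ be the concentric closed ball whose capacity relative to $\mathcal B_a$ is $\delta^nq_P(a)$. Such a ball exists because $n\ge2$, and its radius depends continuously on $P$.

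Let $D_\delta$ be a smooth bounded convex set that contains the ball of radius $1/\delta$ about $0$ and whose boundary misses every $\overline{\mathcal B_a}$. A large, slightly rounded cube with faces midway between lattice planes will do. Then
$$\Omega_{\delta,P}=D_\delta\setminus\bigcup_aH_a$$
is smooth, bounded and connected. Let $T_{\delta,P}$ be the inverse of its Dirichlet Laplacian.

**Lemma 10.** For small $\delta$, $T_{\delta,P}\in\mathcal T$. If $\delta_j\to0$ and $P_j\to P$, then $T_{\delta_j,P_j}\to T_P$.

*Proof.* Let $\lambda_\delta$ be the measure that spreads mass $\delta^nq_P(a)$ uniformly on each sphere $\partial\mathcal B_a$. The trace and Poincaré inequalities on the lattice cubes give
$$\Big|\int\psi\,d\lambda_\delta-\int q_P\psi\Big|\le C\delta\|\psi\|_{W^{1,1}(\mathbb R^n)}.\tag{19}$$
For $\phi\in H^1_0(\Omega_{\delta,P})$, the Cauchy–Schwarz inequality along the radii of $\mathcal B_a\setminus H_a$ gives $\int\phi^2d\lambda_\delta\le\int|\nabla\phi|^2$. With (19) and $q_P\ge\frac12$, we get
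$$\|\phi\|_{H^1}^2\le3\int|\nabla\phi|^2+C\delta\|\phi\|_{H^1}^2.$$
This proves the first claim.

Let $w_\delta$ equal $0$ on each $H_a$, be harmonic in each $\mathcal B_a\setminus H_a$, and equal $1$ elsewhere. Then $\int_{\mathcal B_a}|\nabla w_\delta|^2\le2\delta^n$. By the Poincaré inequality in each $\mathcal B_a$, we have $w_\delta\to1$ strongly in $L^2_{\rm loc}$ and weakly in $H^1_{\rm loc}$. Also $\int\nabla w_\delta\cdot\nabla\phi=\int\phi\,d\lambda_\delta$ for $\phi\in H^1_0(\Omega_{\delta,P})$.

Let $u_j=T_{\delta_j,P_j}F$, with weak $H^1$ limit $u$ along a subsequence. Write $w_j$ and $\lambda_j$ for the corresponding functions and measures. Testing with $w_j\psi$, where $\psi\in C_c^\infty(\mathbb R^n)$, gives
$$\int Fw_j\psi=\int w_j\nabla u_j\cdot\nabla\psi+\int\psi u_j\,d\lambda_j-\int u_j\nabla w_j\cdot\nabla\psi.$$
By (19) and Rellich's theorem, the limit is $\int F\psi=\int(\nabla u\cdot\nabla\psi+q_Pu\psi)$. Hence $u=T_PF$. ∎

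### 6.6. Conclusion

By Lemmas 7, 8(d) and 10 and the compactness of $\mathbb B$, as $\delta\to0$ we have
$$d(T_{\delta,P},T_P)\to0,\qquad g_{T_{\delta,P}}\to g_{T_P}\ \text{ in }C^{k+2}(\mathcal U),$$
uniformly in $P$. For fixed $\delta$, nearby values of $P$ give domains related by diffeomorphisms that are $C^1$-close to the identity. So $T_{\delta,P}$, and hence $g_{T_{\delta,P}}$, is continuous in $P$. By Lemma 9, the family $g_{T_{\delta,P}}$ is good for some small $\delta$.

Choose $P$ by (15). Put $\Omega=\Omega_{\delta,P}$, $g=g_{T_{\delta,P}}$ and $y(x)=(x,z_P(x))$. By Lemma 8(b) and (17), $g$ is analytic, and hence so is $y(x)$. We have
$$f(x):=g(y(x))-g(y(0))=\kappa P_0(x)+O(|x|^{k+1}).$$
Since $\nabla_zg(y(x))=0$, (17) gives
$$|c(y(x))|\le C|\nabla f(x)|=O(|x|^2).\tag{20}$$
In particular $c(y(0))=0$. So $V=u(y(0))\in H^1_0(\Omega)$ is a positive solution of $-\Delta V=V^p$, that is, a profile.

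Set $S(x)=u(y(x))/V-1$. By Lemma 8(b) and the equation $B(1+S)=m_c(1+S)^p$, the map $S$ is analytic into $L^\infty\cap D(B)$. Also $\mathcal E\circ S=f$ and
$$\mathcal G(S)=(m_c-1)(1+S)^p.$$
So (20) gives (3), and it shows that $DS(0)$ maps into $N$. The constraints in (16) show that $DS(0)$ is injective.

To prove surjectivity, let $\varphi\in N$. Define $\dot y$ by $DY(y_\nu(0))\dot y_\nu=\int\chi_\nu V^{p+1}\varphi$. Then $(V\varphi,0)$ solves the linearization of (16) at $y(0)$ in the direction $\dot y$. By Lemma 8(a), it is the derivative of $(u,c)$ in that direction. By (17), $D^2g(y(0))\dot y=0$. Hence $\dot y$ is tangent to $\{\nabla_zg=0\}$, which is the image of $x\mapsto y(x)$. So $\varphi$ lies in the range of $DS(0)$.

Thus $\dim N=K$, and $S$ is a reduction with reduced energy $f$. This proves Theorem D, and with it Theorem B. ∎
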